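# The limit of the weighted sieve for sequences of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to a bounded error, the least number of prime factors that a weighted sieve of fixed dimension $\kappa$ can guarantee in a sequence of degree $g$. The excess over $g$ is bounded for $\kappa<2$, is $\log_2\log\log g+O(1)$ for $\kappa=2$, and is an explicit combination of $\log g$ and $\log\log g$ for $\kappa>2$. Both the sieve weights and the extremal sequences come from a Poisson model for the small prime factors. As an application, an irreducible polynomial $F$ of degree $k\ge3$ with no local obstruction has $\Omega(F(p))\le k+\log_2\log\log k+O(1)$ for infinitely many primes $p$. The previous bound was $k+O(\log k)$.

**Keywords.** weighted sieve; almost-prime; polynomial at prime arguments; Poisson process; ballot theorem

## 1 Introduction

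This paper concerns the number of prime factors that can be guaranteed by sieve information alone. The weighted sieve starts from a sequence of integers $n\le D^g$ whose divisibility properties are known for moduli up to $D^{1-\varepsilon}$, with a proportion $\lambda/p$, on average, divisible by the prime $p$. It produces terms for which $\Omega(n)$, the number of prime factors counted with multiplicity, is small. In dimension $\lambda=1$, Richert [15] obtained $\Omega(n)\le g+O(1)$; see Greaves [7] for refinements. For $\lambda>1$ the classical bound is $g+\lambda\log g+O(1)$; see [8, Chapter 10] and [2, Chapter 11]. Finding the optimal weights is a long-standing problem [9, Section 6], [14]. It does not seem to have been known, in any dimension, whether the excess over $g$ must be unbounded.

A logarithmic excess also appears for an irreducible polynomial $F$ of degree $k$ at prime arguments. Under the necessary local conditions, Richert [15] proved that $\Omega(F(p))\le 2k+1$ infinitely often. Irving [11] reduced this to $k+c\log k+O(1)$ with $c=3.120\ldots$, and Kao [12] obtained $c=1.187\ldots$. Irving [11, Section 6] traced the logarithm to the two-dimensional upper bound sieve, and raised the possibility of reducing it by better weights. It is shown here that, for an absolute constant $C$ and all $k\ge3$,
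$$\Omega(F(p))\le k+\log_2\log\log k+C\qquad\text{for infinitely many primes }p,$$
where $\log_2$ denotes the logarithm to base 2. Apart from the value of $C$, no better bound follows from the underlying sieve axioms.

Section 2 states the axioms and recalls the one sieve theorem that is needed. Section 3 reduces the choice of weights, and the construction of extremal sequences, to two problems about independent Poisson variables. These problems are solved in Section 4. The outcome is Theorem 6, which gives the limit of the weighted sieve to within $O(1)$ in every fixed dimension. Section 5 applies the theorem to polynomials, including the reducible polynomials studied by Franze and Kao [5].

## 2 Preliminaries

A finite sequence with non-negative weights, normalized to total mass one, will be regarded as a random integer. The letters $p,q$ denote primes. Fix $\lambda>0$, and let $h$ be a multiplicative function on the squarefree integers with
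$$0\le h(p)<1,\qquad \sum_{p\le x}h(p)\log p=\lambda\log x+O(1). \tag{1}$$
Write $h(\mathcal M)=\sum_{m\in\mathcal M}h(m)$. Call a quantity *negligible* if it is $O_A((\log D)^{-A})$ for every $A$.

**Definition 1.** For each large integer $D$, let $n\le D^g$ be a random positive integer. This is an *ordinary family* of dimension $\lambda$ and degree $g$ if, for some fixed $h$ as in (1) and every $\varepsilon>0$, the sums
$$\sum_{\substack{d\le D^{1-\varepsilon}\\ d\text{ squarefree}}}\big|\mathbb P(d\mid n)-h(d)\big|, \tag{2}$$
$$\sum_{D^\varepsilon\le p\le D^{1-\varepsilon}}\mathbb P(p^2\mid n) \tag{3}$$
are negligible. In this case put $\kappa=\lambda$ and $\mathbb P'=\mathbb P$.

In a *family with prime argument*, $n$ is defined jointly with a variable $t$ uniform on the integers in $(D,2D]$, and $\mathbb P'=\mathbb P(\,\cdot\mid t\text{ prime})$. The requirement is that (3) and the sums
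$$\sum_{\substack{d\le D^{1/2-\varepsilon}\\ d\text{ squarefree}}}\big|\mathbb P'(d\mid n)-h(d)\big|, \tag{4}$$
$$\sum_{\substack{ad\le D^{1-\varepsilon}\\ ad\text{ squarefree}}}\Big|\mathbb P\big(d\mid n,\ (d,t)=1,\ a\mid t\big)-\frac{h(d)\varphi(d)}{ad}\Big| \tag{5}$$
are negligible. In this case put $\kappa=\lambda+1$.

For $\kappa\in\{\lambda,\lambda+1\}$, let $R(\lambda,\kappa,g)$ be the least integer $r\ge0$ such that every family with these parameters has $\mathbb P'(\Omega(n)\le r)>0$ for all large $D$.

The basic example is $n=|F(t)|$. There (4) comes from the Bombieri–Vinogradov theorem, while (5) is the information on $tF(t)$ used in [11, 12, 5].

Terms $o(\cdot)$ refer to $D\to\infty$ with all other parameters fixed. Put $V(z)=\prod_{p<z}(1-h(p))$ and $V=V(D)$. By (1) and partial summation, $h(p)\to0$, $V\asymp(\log D)^{-\lambda}$, and for $2\le y<x$
$$\sum_{y\le p<x}h(p)=\lambda\log\frac{\log x}{\log y}+O\Big(\frac1{\log y}\Big),\qquad
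\frac{V(y)}{V(x)}=\Big(\frac{\log x}{\log y}\Big)^{\lambda}\Big(1+O\Big(\frac1{\log y}\Big)\Big). \tag{6}$$

The following form of the fundamental lemma is a consequence of the beta-sieve theorem, whose upper and lower sieve functions both tend to 1.

**Lemma 2** [6, Theorem 11.13]. *There is an integer $s=s(\lambda)\ge2$ with the following property. Let $h_*$ be multiplicative, with $0\le h_*(p)<1$ and*
$$\prod_{y\le p<x}(1-h_*(p))^{-1}\le\Big(\frac{\log x}{\log y}\Big)^{\lambda+1}\Big(1+\frac B{\log y}\Big)\qquad(2\le y<x).$$
*Let $E_p$ be events in a finite measure space, indexed by a set $\mathcal P$ of primes below $z$. For $d$ a product of distinct primes of $\mathcal P$, write the measure of $\bigcap_{p\mid d}E_p$ as $Xh_*(d)+r_d$, where $X\ge0$. If $z\ge z_0(\lambda,B)$, then the measure of the set where no $E_p$ occurs differs from $M=X\prod_{p\in\mathcal P}(1-h_*(p))$ by at most*
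$$\tfrac12M+\sum_{d\le z^{s-1}}|r_d|.$$

Note that $s$ does not depend on $B$. This is why the constants below do not depend on the family.

For squarefree $m$ and $0<v<1$, let $S(m,v)$ be the event that $m\mid n$ and every prime factor of $n$ below $D^v$ divides $m$.

**Lemma 3.** *Fix $0<\eta\le v<1$. Let $\mathcal M$ be a set of squarefree integers with no prime factor below $D^\eta$.*

*(i) If all $m\in\mathcal M$ satisfy $m\le D^{1/2-sv}$, then $\sum_{m\in\mathcal M}\mathbb P'(S(m,v))\ge\frac12Vh(\mathcal M)+o(V)$.*

*(ii) If all $m\in\mathcal M$ satisfy $m\le D^{1-sv}$, then $\sum_{m\in\mathcal M}\mathbb P'(S(m,v))\le2v^{-\kappa}Vh(\mathcal M)+o(V)$.*

**Proof.** Restrict $\mathbb P'$ to $\{m\mid n\}$. Apply Lemma 2 with $X=h(m)$ and $E_p=\{p\mid n\}$, for the primes $p<D^v$ not dividing $m$. Since $m$ has at most $1/\eta$ prime factors, (6) gives
$$M=(1+o(1))\,h(m)\,v^{-\lambda}V$$
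uniformly in $m$. The moduli $md$ are at most $D^{1/2-v}$ in (i) and $D^{1-v}$ in (ii). Each modulus arises from at most $2^{1/\eta}$ values of $m$. So (2) and (4) give (i) for both kinds of family, and (2) gives (ii) for ordinary families.

For (ii) with a prime argument, sift $t$ as well, as in Irving [11, Lemma 4.2]. Restrict $\mathbb P$ to $\{m\mid n,\ (m,t)=1\}$, and take $X=h(m)\varphi(m)/m$. Let $E_p$ be the disjoint union of $\{p\mid t\}$ and $\{p\mid n,\ p\nmid t\}$, with
$$1-h_*(p)=(1-h(p))(1-1/p).$$
The remainders are negligible in total by (5). By Mertens' formula,
$$M\le(1+o(1))\,h(m)\,v^{-\lambda}V/(v\log D).$$
The sifted set contains $S(m,v)\cap\{t\text{ prime}\}$. Division by $\mathbb P(t\text{ prime})\sim1/\log D$ completes the proof. $\square$

## 3 The Poisson model

Richert's weights [15] rest on the identity
$$\Omega(n)=\frac{\log n}{\log D}+\operatorname{exc}(n),\qquad \operatorname{exc}(n):=\sum_{p}\Big(1-\frac{\log p}{\log D}\Big), \tag{7}$$
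where the sum runs over the prime factors of $n$ with multiplicity. A prime near $D^{1-u}$ contributes about $u$ to the excess. Such primes have total density of order $u$. Their multiples can only be sifted up to about $D^u$, which by Lemma 3 costs a factor $u^{-\kappa}$. The product $u^{2-\kappa}$ of these three quantities governs both results of this section.

Take a step length $\Delta>0$, and put
$$u_j=e^{-j\Delta},\qquad \mu=\lambda\Delta,\qquad \beta=e^{(\kappa-2)\Delta},$$
so that $\beta^j=u_j^{2-\kappa}$. Throughout, $\Delta$ lies in a compact subinterval of $(0,\infty)$ determined by $\lambda$ and $\kappa$. Unless otherwise indicated, constants $c,C$ depend only on $\lambda$ and $\kappa$, and $C$ may change from line to line.

By (6), for fixed $v>0$ the primes in $[D^{vu_l},D^{vu_{l-1}})$ have total $h$-mass $\mu+o(1)$. In the independent model of Kubilius [13], the numbers of prime factors in these blocks therefore converge to independent Poisson$(\mu)$ variables. Accordingly, give a finite vector $N=(N_l)$ of non-negative integers the *weight*
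$$w(N)=\prod_l\frac{\mu^{N_l}}{N_l!},$$
with weight 1 for the empty vector. Since $h(p)\to0$, the sum of $h(m)$ over squarefree $m$ formed from $N_l$ primes of the $l$th block, for each $l$, is $w(N)+o(1)$.

### 3.1 Sieve weights

Instead of removing all small prime factors, the following sieve prescribes their pattern.

**Proposition 4.** *Let $K\ge1$. Let $\mathcal N$ be a non-empty set of vectors $(N_1,\dots,N_J)$ with $N_l\le Kl$ for all $l$ and $\sum_lN_l\le L$. For $0\le j\le J$, let $H_j$ be the total weight of the distinct tails $(N_{j+1},\dots,N_J)$ of vectors in $\mathcal N$. If $2\le g\le e^{J\Delta}$, then in every family of degree $g$ the inequality*
$$\Omega(n)\le g+L+C_K\sum_{j=0}^J\beta^j\frac{H_j}{H_0} \tag{8}$$
*holds with $\mathbb P'$-probability $\gg V$ as $D\to\infty$. Here $C_K$ depends only on $\lambda,\kappa,K$.*

**Proof.** Constants in this proof may depend on $K$. Put $G=\sum_{l\ge1}lu_{l-1}$, and define $v$ by
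$$v(KG+s)=\min(\tfrac12,e^{-\Delta}).$$
For $1\le l\le J$, let $I_l$ be the set of primes in $[D^{vu_l},D^{vu_{l-1}})$, and let $N_l$ be the number of them dividing $n$. Let $W$ be the event that $n$ has no prime factor below $D^{vu_J}$ and $(N_1,\dots,N_J)\in\mathcal N$.

The event $W$ is a disjoint union of events $S(m,v)$ with $m\le D^{vKG}\le D^{1/2-sv}$. So Lemma 3(i) gives, for large $D$,
$$\mathbb P'(W)\ge VH_0/3. \tag{9}$$

For $0\le j<J$, let $Q_j$ be the set of primes $q\ge D^v$ in $(D^{1-u_j},D^{1-u_{j+1}}]$, and let $\omega_j$ be the number of them dividing $n$. By (6), $h(Q_j)\le Cu_j$ for large $D$.

By (3), outside an event of $\mathbb P'$-probability $o(V)$, no prime of any $I_l$ or $Q_j$ divides $n$ twice. On $W$, all other prime factors exceed $D^{1-u_J}\ge D^{1/2}$. There are at most $2g$ of these, and each contributes at most $u_J\le1/g$ to the excess. So on $W$, outside the exceptional event, (7) gives
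$$\Omega(n)\le g+L+2+T,\qquad T:=\sum_{j=0}^{J-1}u_j\omega_j. \tag{10}$$

To estimate $\omega_j$, the small prime factors are split at a point depending on $n$, a device going back to Erdős [3]. Suppose that $W$ occurs and that $q\in Q_j$ divides $n$. Let $i\le J-j$ be the largest positive integer with $N_{j+i}\ge i$, or put $i=0$ if there is none. Let $m$ be the product of

- the prime $q$;
- the $i$ smallest primes of $I_{j+i}$ dividing $n$;
- all primes below $D^{vu_{j+i}}$ dividing $n$.

Then $S(m,vu_{j+i})$ occurs. For each $l\ge1$, at most $l$ primes of $I_{j+l}$ divide $m$, so
$$m\le D^{1-u_{j+1}+vu_jG}\le D^{1-svu_j}\le D^{1-svu_{j+i}}.$$
Different primes $q$ give different $m$. The set $\mathcal M_{j,i}$ of all $m$ that can arise in this way satisfies
$$h(\mathcal M_{j,i})\le h(Q_j)\,\frac{\mu^i}{i!}\,H_{j+i}+o(1).$$
Now apply Lemma 3(ii), and use $u_j^2u_{j+i}^{-\kappa}=e^{2i\Delta}\beta^{j+i}$. For large $D$ this gives
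$$\mathbb E'[T1_W]\le CV\sum_{j=0}^{J-1}\sum_{i=0}^{J-j}\frac{(\mu e^{2\Delta})^i}{i!}\beta^{j+i}H_{j+i}+o(V)\le CV\sum_{j=0}^J\beta^jH_j.$$
By Markov's inequality and (9), the bound $T\le C\sum_j\beta^jH_j/H_0$ holds on a part of $W$ of probability at least $VH_0/6$. Together with (10) this proves (8), since the term $j=0$ absorbs the constant 2. $\square$

### 3.2 Extremal families

The axioms do not detect dependence between a prime factor near $D^{1-u}$ and other prime factors above $D^u$. So large primes can be reassigned to those integers that would otherwise have small excess.

**Proposition 5.** *There are constants $c,C>0$ with the following property. Let $\psi_j=\psi_j(N_1,\dots,N_j)\in[0,1]$, for $1\le j\le J$, be functions such that*
$$\sum_{N_1,\dots,N_j}w(N_1,\dots,N_j)\,\psi_j\le c\beta^j\qquad(1\le j\le J), \tag{11}$$
$$\sum_{j=1}^J(N_j+\psi_j)\ge L\qquad\text{for every }(N_1,\dots,N_J). \tag{12}$$
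*If $g\ge Ce^{J\Delta}$, then $R(\lambda,\kappa,g)\ge g+L-C$.*

**Proof.** Taking $N=0$ in (12) shows that $L\le J$.

*The initial integer.* Put $K=\lceil\lambda\rceil$. Choose a set $\mathcal P$ of primes greater than $K$ so that (1) holds for $h(p)=(K/p)1_{p\in\mathcal P}$. For instance, go through these primes in order, and admit $p$ whenever this keeps $\sum_{q\le p}h(q)\log q$ at most $\lambda\sum_{K<q\le p}(\log q)/q$. The difference between the two sums then stays bounded.

Put $y_j=D^{u_j/2}$. For $1\le j\le J$, let $I_j$ be the set of primes in $[y_j,y_{j-1})$, and let $Q_j$ be the set of primes in $(D/y_j,D/y_{j+1}]$. By (6), for large $D$,
$$u_j/C\le\sigma_j:=h(Q_j)\le Cu_j.$$

Let $x$ be uniform on $\{1,\dots,D^{J+s}\}$, and independent of $t$ if there is a prime argument. Let $m$ be the product of the primes $p\le D$ in $\mathcal P\setminus\bigcup_jQ_j$ that divide $(x+1)\cdots(x+K)$. For squarefree $d$ composed of primes $p\le D$ outside $\bigcup_jQ_j$,
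$$|\mathbb P(d\mid m)-h(d)|\le K^{\Omega(d)}D^{-J-s}. \tag{13}$$

Let $m_j$ be the product of the prime factors of $m$ below $y_j$. Let $\mathbb P^*$ be the law under which primes occur independently with probabilities $h(p)$. If $b$ is a product of at most $2J$ distinct primes of $\mathcal P$ below $y_j$, then for large $D$
$$\tfrac13\,\mathbb P^*(m_j=b)\le\mathbb P(m_j=b)\le2\,\mathbb P^*(m_j=b)\qquad(0\le j\le J). \tag{14}$$
This is Lemma 2, applied on the event $\{b\mid m\}$. Indeed $b\le D^J$, so the main term is at least $D^{-J-o(1)}$, whereas by (13) the remainders total $O(D^{-J-1})$.

*A conditional estimate.* Let $N_l$ be the number of primes of $I_l$ dividing $m$, and put $N_l'=\min(N_l,l^2)$. Define
$$\chi_j=\psi_j(N_1',\dots,N_j')\,1(\Omega(m_0)\le2J),$$
multiplied also by $1(t\text{ prime})$ if there is a prime argument. Let $\mathcal G_j$ be generated by $m_j$ and, in that case, by the set of primes below $y_j$ dividing $t$. Then for large $D$
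$$\mathbb E[\chi_j\mid\mathcal G_j]\le Cc\,u_j^2, \tag{15}$$
with $C$ independent of $c$.

To see this, first omit the factor involving $t$. By (14) and independence under $\mathbb P^*$, the conditional expectation is at most $6\,\mathbb E^*\psi_j(N_1',\dots,N_j')$. Under $\mathbb P^*$, the vector $(N_1,\dots,N_J)$ converges in total variation to a vector of independent Poisson$(\mu)$ variables. For such a variable $N$,
$$\mathbb P(N\ge l^2)\le(1+\mu e^\mu l^{-2})\,\mathbb P(N=l^2).$$
So the truncations increase the probability of any vector by at most a bounded factor. By (11), the conditional expectation is therefore at most
$$Cc\,e^{-\mu j}\beta^j=Cc\,u_j^{2+\lambda-\kappa}.$$
This is (15) for ordinary families.

With a prime argument there is one more factor, the conditional probability that $t$ is prime given its prime factors below $y_j$. This is at most $Cu_j$, by Lemma 2 and the prime number theorem if $su_j\le1$, and trivially otherwise. So (15) holds in both cases.

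*Attaching large primes.* Put
$$\xi_j=1+\frac{2\,(\chi_j-\mathbb E[\chi_j\mid\mathcal G_j])}{u_{j+1}\sigma_j}.$$
By (15), $c$ can be fixed so small that
$$\mathbb E[\xi_j\mid\mathcal G_j]=1,\qquad \frac{2\chi_j}{u_{j+1}}\le\sigma_j\xi_j\le\sigma_j+\frac2{u_{j+1}}. \tag{16}$$
For large $D$, each number $h(q)\xi_j$ with $q\in Q_j$ lies in $[0,1]$. Lay intervals of these lengths end to end, and select the primes whose intervals meet an independent uniform translate of $\mathbb Z$. Each $q$ is selected with conditional probability $h(q)\xi_j$, and the number selected differs from $\sigma_j\xi_j$ by at most 1.

Let $m'$ be the product of $m$ and all the selected primes. Then
$$\frac{\log m'}{\log D}\le K(J+s+1)+\sum_{j=1}^J\Big(\sigma_j+\frac2{u_{j+1}}+1\Big)\le Ce^{J\Delta}\le g.$$
Finally, let $n$ be $m'$ times the product of the first $\lfloor\log(D^g/m')/\log(2D)\rfloor$ primes in $(D,2D]$. Then $n$ is squarefree and $n\le D^g$. For large $D$, (7) gives
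$$\Omega(n)\ge g+\operatorname{exc}(m')-2.$$

Every term of $\operatorname{exc}(m')$ is non-negative. If $\Omega(m_0)>2J$, then $\operatorname{exc}(m')\ge J\ge L$. Otherwise, $\mathbb P'$-almost surely, (16) and (12) give
$$\operatorname{exc}(m')\ge\sum_{l=1}^JN_l'(1-u_{l-1}/2)+\sum_{j=1}^J(\chi_j-u_{j+1}/2)\ge L-C,$$
because $\sum_ll^2u_{l-1}\le C$. Thus $\Omega(n)\ge g+L-C$ holds $\mathbb P'$-almost surely.

*Verification of the axioms.* The sum (3) vanishes. The sum (4) is negligible by (13), since the primes in $\bigcup_jQ_j$ exceed $D^{1/2}$ and $m$ is independent of $t$.

A squarefree $d\le D$ has at most one prime factor in $\bigcup_jQ_j$. If it has none, then (13) applies. If $d=qd'$ with $q\in Q_j$, then $d'<y_j$, so $\{d'\mid m\}\in\mathcal G_j$. Hence by (16)
$$\mathbb P(d\mid n)=h(q)\,\mathbb E[\xi_j1(d'\mid m)]=h(q)\,\mathbb P(d'\mid m). \tag{17}$$
So every term of (2) is $O(K^{\Omega(d)}/D)$, and (2) is negligible.

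For (5), independence of $m$ and $t$ gives an error $O((2K)^{\Omega(d)}/D)$ when $d$ has no factor in $\bigcup_jQ_j$. If $d=qd'$ with $q\in Q_j$, then $ad'<y_j$. So the argument of (17) applies to the event $\{d'\mid m,\ (d',t)=1,\ a\mid t\}\in\mathcal G_j$.

It remains to impose $q\nmid t$, and to insert the factor $1-1/q$ in the main term. When $q\mid t$, the integer $t$ is composite, so $\xi_j\le1$. Each of the two changes therefore costs $O(h(q)/q)=O(1/D)$. Hence (5) is negligible. $\square$

## 4 The limit of the weighted sieve

For $\kappa>2$, define $\ell\in(0,\lambda)$ and $\alpha>0$ by
$$\ell\Big(1+\log\frac\lambda\ell\Big)=\kappa-2,\qquad \alpha=\log\frac\lambda\ell. \tag{18}$$
There is a unique solution, because the left side of the first equation increases from 0 to $\lambda$ on $(0,\lambda)$. For $g\ge3$ put
$$\Phi_{\lambda,\kappa}(g)=\begin{cases}0&\text{if }\kappa<2,\\[2pt] \log_2\log\log g&\text{if }\kappa=2,\\[2pt] \ell\log g+\dfrac3{2\alpha}\log\log g&\text{if }\kappa>2.\end{cases}$$

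**Theorem 6.** *Fix $\lambda>0$ and $\kappa\in\{\lambda,\lambda+1\}$. Then, for $g\ge3$,*
$$R(\lambda,\kappa,g)=g+\Phi_{\lambda,\kappa}(g)+O_\lambda(1).$$
*Moreover, there is a constant $C=C(\lambda)$ such that every family with these parameters satisfies*
$$\mathbb P'\big(\Omega(n)\le g+\Phi_{\lambda,\kappa}(g)+C\big)\gg(\log D)^{-\lambda}\qquad(D\to\infty).$$

For example, for ordinary families of dimension 3 the coefficient of $\log g$ is $\ell=0.304\ldots$, in place of the classical value 3.

The proof occupies the rest of this section. A family of degree $g$ also has every larger degree, so it may be assumed that $g$ is large.

### 4.1 The case $\kappa<2$

Take $\Delta=1$, so that $\beta<1$. In Proposition 4 let $J=\lceil\log g\rceil$, $L=0$ and $\mathcal N=\{0\}$. Then every $H_j$ equals 1, and the sum in (8) is bounded. The lower bound is Proposition 5 with $J=1$, $\psi_1=0$ and $L=0$.

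The choice $\mathcal N=\{0\}$ amounts to Richert's weights. As a check, for $\kappa=2$ it makes the sum in (8) equal to $J+1$, which recovers the order of magnitude found by Irving.

### 4.2 The case $\kappa=2$

Here $\lambda\in\{1,2\}$. Take $\Delta=1/\lambda$, so that $\mu=\beta=1$. Think of $N$ as placing $N_l$ points at the index $l$. Given positive integers $a_1,a_2,\dots$, put $\tau_i=a_1+\dots+a_i$ and $\tau_0=0$, and call $(\tau_{i-1},\tau_i]$ the $i$th *stage*.

**Upper bound.** Take
$$a_i=2^{2^i+1},\qquad L=\lceil\log_2\log\log g\rceil,\qquad J=\tau_{L+1}.$$
Then $J\ge2\log g$, so $e^{J\Delta}\ge g$. Let $\mathcal N$ consist of the vectors with exactly one point in each of the first $L$ stages, and none in the last. Thus $H_0=a_1\cdots a_L$.

For $\tau_{i-1}\le j<\tau_i$ there are at most $a_i\cdots a_L$ distinct tails, each of weight 1. Since $a_1\cdots a_{i-1}=2^{2^i+i-3}$,
$$\sum_{j=0}^J\frac{H_j}{H_0}\le1+\sum_{i=1}^{L+1}\frac{a_i}{a_1\cdots a_{i-1}}=1+\sum_{i=1}^{L+1}2^{4-i}\le17.$$
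Proposition 4, with $K=1$, gives the upper bound.

**Lower bound.** Let $A=\lceil1/c\rceil$ for $c$ as in Proposition 5, and define the stages recursively by
$$a_i=A\prod_{l=1}^{i-1}(1+\tau_l).$$
Put $J=\tau_L$. Let $X_i$ be the number of points in the first $i$ stages, minus $i$. For $j$ in the $i$th stage, put $\psi_j=1/a_i$ if
$$X_{i-1}=\min(X_0,\dots,X_{i-1})\quad\text{and}\quad N_l=0\ \text{ for }\tau_{i-1}<l\le j,$$
and put $\psi_j=0$ otherwise.

The sequence $X_i$ decreases by at most 1 at each step. So it attains a new strict minimum at least $-X_L=L-\sum_lN_l$ times. At each such time the $\psi_j$ of that stage sum to 1. This proves (12).

Suppose next that $\psi_j\ne0$, with $j$ in stage $i$. For $1\le r\le i$, the inequality $X_{i-1}\le X_{i-r}$ says that at most $r-1$ points of $(N_1,\dots,N_j)$ lie beyond $\tau_{i-r}$. So there are at most $i-1$ points, and the $r$th from the right, if present, has index at most $\tau_{i-r}$. There are at most $\prod_{l=1}^{i-1}(1+\tau_l)=a_i/A$ such vectors, each of weight at most 1. This proves (11).

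Finally, $a_{i+1}=a_i(1+\tau_i)$ gives $1+\tau_{i+1}\le(1+\tau_i)^2$ for $i\ge1$. Hence $J\le(1+A)^{2^{L-1}}$. The condition $g\ge Ce^{J\Delta}$ therefore holds for some $L=\log_2\log\log g-O(1)$, and Proposition 5 gives the lower bound.

### 4.3 The case $\kappa>2$

The exponent $3/2$ below comes from a ballot estimate, as in Bramson's logarithmic correction for branching Brownian motion [1]. Barrier conditions on the prime factors of an integer are familiar from the work of Ford [4].

Put $\theta=e\mu/\beta$, so that
$$\log\theta=1+\log(\lambda\Delta)-(\kappa-2)\Delta.$$
By (18), this function of $\Delta$ vanishes at $1/\ell$, with derivative $-\ell\alpha$. For each large integer $L$ there is therefore a $\Delta\in[1/(2\ell),1/\ell]$ with
$$\theta^L=L^{3/2},\qquad L\Delta=\frac1\ell\Big(L-\frac3{2\alpha}\log L\Big)+O\Big(\frac{(\log L)^2}L\Big). \tag{19}$$
Use this $\Delta$, and put $J=L$. Since $\mu\to e^\alpha$ as $L\to\infty$, it may be assumed that $\mu\ge e^{\alpha/2}>1$.

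By (19), the condition $g\le e^{J\Delta}$ can be met with $L=\Phi_{\lambda,\kappa}(g)+O(1)$. With another choice of the bounded term, so can $g\ge Ce^{J\Delta}$. It remains to construct the functions $\psi_j$ and the set $\mathcal N$.

Let $Z_j=N_1+\dots+N_j-j$. For $y\ge1$, let $f(i,y)$ be the total weight of the vectors $(N_1,\dots,N_i)$ for which $Z$ first reaches $-y$ at time $i$. For a walk with independent, identically distributed integer steps of size at least $-1$, the hitting time theorem [10] states that this event has probability $(y/i)\,\mathbb P(Z_i=-y)$. Hence $f(i,y)=0$ for $y>i$, and otherwise
$$f(i,y)=\frac yi\,\frac{(\mu i)^{i-y}}{(i-y)!}\le y\mu^{-y}(e\mu)^ii^{-3/2}. \tag{20}$$
Concavity of $\log(1+i)$ and (19) give $\theta^i\le(i+1)^{3/2}$ for $0\le i\le L$. Therefore
$$f(i,y)\le Cy\mu^{-y}\beta^i\qquad(1\le i\le L+1). \tag{21}$$

**Lower bound.** Let $\psi_j$ be the indicator that $Z$ first reaches $-y$ at time $j$, for some $y>y_0$. By (21), condition (11) holds when $y_0$ is a sufficiently large integer constant. Also $\sum_j\psi_j\ge-Z_L-y_0$, which is (12) with $L-y_0$ in place of $L$. Proposition 5 gives the lower bound.

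**Upper bound.** Let $\mathcal N_0$ be the set of vectors with $Z_j\ge0$ for all $j\le L$ and $Z_L=0$. Appending a zero coordinate, and using (20), Stirling's formula and (19), shows that its total weight is
$$w(\mathcal N_0)=f(L+1,1)\asymp(e\mu)^LL^{-3/2}=\beta^L. \tag{22}$$
In the same way, the tails that can follow $Z_j=y$ have total weight at most $f(L-j+1,y+1)$.

Let $U_j(y)$ be the total weight of the vectors $(N_1,\dots,N_j)$ with $Z_1,\dots,Z_j\ge0$ and $Z_j=y$. Prefixing a coordinate equal to 2 multiplies the weight by $\mu^2/2$, and produces a strictly positive walk of $j+1$ steps ending at $y+1$.

For any integer walk with this endpoint, at most $y+1$ of the cyclic shifts are strictly positive. Indeed, when the steps are extended periodically, the heights at successive starting points of such shifts increase strictly, and the gain over one period is $y+1$. Averaging over shifts gives
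$$U_j(y)\le\frac2{\mu^2}\,\frac{y+1}{j+1}\,\frac{(\mu(j+1))^{j+y+2}}{(j+y+2)!}=2e\,\frac{y+1}{j+1}\,\mu^y(e\mu)^j\pi_j(y),$$
where $\pi_j(y)$ is the probability that a Poisson$(j+1)$ variable equals $j+y+2$. By Stirling's formula and an exponential moment bound,
$$\pi_j(y)\le\min\big((j+1)^{-1/2},\ e^{j+1}2^{-y}\big). \tag{23}$$

Let $\nu$ be the probability measure on $\mathcal N_0$ proportional to $w$. Put $j^*=1+\min(j,L-j)$, so that $(j+1)(L-j+1)\ge j^*L/2$. The bound on $U_j(y)$, together with (20) and (22), gives
$$\nu(Z_j=y)\le C(y+1)^2(j^*)^{-3/2}(j+1)^{1/2}\pi_j(y). \tag{24}$$

For a positive integer $K$, let $\mathcal N$ consist of the vectors in $\mathcal N_0$ such that
$$(j^*)^{1/10}-K\le Z_j<Kj\qquad(1\le j\le L).$$
By (23) and (24),
$$\nu(\mathcal N_0\setminus\mathcal N)\le C\sum_{i>K^{10}}i^{-6/5}+C\sum_{j\ge1}\sum_{y\ge Kj}(y+1)^2(j+1)^{1/2}e^j2^{-y}.$$
The right side does not depend on $L$, and tends to 0 as $K\to\infty$. Fix $K$ so that it is at most $1/2$. Then $H_0\ge\beta^L/C$ by (22), and every vector in $\mathcal N$ has $N_j\le Z_j+1\le Kj$.

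For $1\le j\le L$, (21) gives
$$H_j\le C\beta^{L-j}\sum_{\substack{y\ge0\\ y\ge(j^*)^{1/10}-K}}(y+1)\mu^{-y}.$$
A given $y$ occurs in this sum for at most $2(y+K)^{10}$ values of $j$. Hence
$$\sum_{j=0}^L\beta^j\frac{H_j}{H_0}\le1+C\sum_{y\ge0}(y+K)^{10}(y+1)\mu^{-y}\le C.$$
Proposition 4 gives the upper bound, and Theorem 6 is proved. $\square$

## 5 Application to values of polynomials

**Corollary 7.** *Let $F\in\mathbb Z[x]$ have degree $k\ge3$, and be a product of $r$ irreducible polynomials, no two of them proportional. There is a constant $C_r$, depending only on $r$, such that the following hold as $D\to\infty$.*

*(i) Suppose that $F(0)\ne0$, and that for every prime $q$ there is an integer $a$ with $q\nmid aF(a)$. Then there are $\gg_FD/(\log D)^{r+1}$ primes $p\in(D,2D]$ with*
$$\Omega(|F(p)|)\le k+\Phi_{r,r+1}(k)+C_r.$$

*(ii) Suppose that $F$ has no fixed prime divisor. Then there are $\gg_FD/(\log D)^r$ integers $t\in(D,2D]$ with*
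$$\Omega(|F(t)|)\le k+\Phi_{r,r}(k)+C_r.$$

**Proof.** Let $t$ be uniform on the integers in $(D,2D]$, and put $n=|F(t)|$. For large $D$, $1\le n\le D^{k+1}$. For all large $p$, the polynomial $F$ has at most $k$ roots modulo $p^2$. So $\mathbb P(p^2\mid n)\le k(p^{-2}+D^{-1})$, and (3) is negligible.

For (i), let $\rho(d)$ count the roots of $F$ modulo $d$ that are coprime to $d$, and put $h(d)=\rho(d)/\varphi(d)$. The hypothesis gives $h(p)<1$. The rest of (1), with $\lambda=r$, follows from the prime ideal theorem [2, Proposition 10.1]. The sum (4) is negligible by the Bombieri–Vinogradov theorem and the bound $\rho(d)\le k^{\Omega(d)}$; see [11, Lemma 2.2] or [5, Section 2]. By the Chinese remainder theorem each term of (5) is at most $\rho(d)/D$, so (5) is negligible too.

For (ii), let $\rho(d)$ count all roots modulo $d$, and put $h(d)=\rho(d)/d$. Then (1) holds as before, and each term of (2) is at most $\rho(d)/D$.

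In both cases Theorem 6 applies with $g=k+1$. $\square$

For $r=1$, part (i) is the bound $k+\log_2\log\log k+C$ stated in the introduction. By part (ii), the same bound holds at integer arguments for a product of two irreducible polynomials.

For fixed $r\ge2$, and factors of equal degree, Franze and Kao [5] obtained an excess of order $\sqrt k$ at prime arguments. Part (i) reduces this to order $\log k$. For $r=2$ the coefficient of $\log k$ is $0.373\ldots$.

The constants $C_r$ have not been computed, so no improvement is claimed on the tables for small degrees in [11, 12, 5]. The lower bounds of Theorem 6 concern the axioms of Definition 1, and not polynomial values themselves, which are expected to have exactly $r$ prime factors infinitely often. They show that a proof of $\Omega(F(p))\le\deg F+O(1)$ must use information about $F$ beyond those axioms.
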